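\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\hP}{\hat{\mathbb P}}
\newcommand{\hE}{\hat{\mathbb E}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathbb G}
\newcommand{\BK}{\mathcal{BK}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\m}{\mathbf m}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\Bx}{\operatorname{Box}}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}

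\title[Scaling limits of biased walk in supercritical percolation]{Critical speed and scaling limits for the biased random walk on the supercritical percolation cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the exact tail asymptotics of the regeneration time of the biased random walk on the supercritical percolation cluster of $\Z^d$, for every $d\ge2$, every $p>p_c$ and every bias. It follows that the speed is zero at the critical bias, as Fribergh and Hammond conjectured, and that the displacement there is asymptotic to a constant multiple of $n/\log n$. Beyond the critical bias, the rescaled walk converges to the inverse of a stable subordinator if the direction of the bias is irrational. If the direction is rational, it converges along geometric sequences to the inverse of a semi-stable subordinator. We also identify the limiting fluctuations throughout the non-diffusive part of the ballistic regime.
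\end{abstract}

\maketitle

\section{Introduction}

A particle driven through a disordered medium may be slowed by a stronger drive, because it is pushed into dead ends that it can leave only by working against the field. When the resulting delays are heavy-tailed, the long-time motion should be governed by stable laws, as it is for random walk in a one-dimensional random environment \cite{KKS}.

The basic multi-dimensional example is the biased walk on the supercritical percolation cluster, which comes from the physics literature \cite{BD}. Berger, Gantert and Peres \cite{BGP} and Sznitman \cite{Sz} proved that its speed is positive at weak bias and zero at strong bias. Fribergh and Hammond \cite{FH14} proved that a single critical bias separates the two regimes. They conjectured that the speed is zero at this bias, and they raised the problem of finding the scaling limits of the walk. In this article we prove the conjecture and identify the limits, in every dimension.

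\subsection{Model definition}
Let $d\ge2$, and let $P_p$ be bond percolation on $\Z^d$ with parameter $p\in(p_c,1)$ and infinite cluster $K_\infty$. Fix a unit vector $\vec\ell$ and a strength $\lambda>0$, and put
\[
h(x)=x\cdot\vec\ell,\qquad \beta=2\lambda,\qquad \G=h(\Z^d).
\]
An open edge $[x,y]$ has conductance $e^{\lambda(h(x)+h(y))}$, and a closed edge has conductance zero. Let $\pi(x)$ be the sum of the conductances at $x$. In the configuration $\omega$, the walk $X$ crosses edges with probabilities proportional to their conductances. Its law from $x$ is $P^\omega_x$, and the annealed law is $\PP=P_p[\,\cdot\mid0\in K_\infty]\times P_0^\omega$.

We call $\vec\ell$ \emph{rational} if $\G$ is discrete, that is, if $\vec\ell$ is proportional to an integer vector. A function on $\R$ is \emph{$\G$-periodic} if it is invariant under translation by the closure of $\G$. For irrational $\vec\ell$, this means that it is constant.

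\subsection{Results}
The \emph{backtrack} of a path that starts at $x$ is the supremum of $h(x)-h(y)$ over its vertices $y$. For $x\in K_\infty$, let $\BK(x)$ be the least backtrack of an infinite simple open path from $x$, and put $\BK=0$ off $K_\infty$. It is proved in \cite{FH14} that $P_p[\BK(0)>r]=e^{-\zeta r+o(r)}$ for some $\zeta\in(0,\infty)$. Set
\[
\gamma=\zeta/\beta,\qquad\lambda_c=\zeta/2 .
\]
The velocity $v=\lim X_n/n$ exists \cite{Sz}. By \cite{FH14}, $h(v)>0$ if $\gamma>1$, $v=0$ if $\gamma<1$, and the usual central limit theorem holds if $\gamma>2$.

Sznitman's regeneration times cut the trajectory into blocks that, apart from the first, are independent with a common law $\hP$ (see Section~\ref{s.regen}). Let $\tau$ be the duration of a block and $\m$ its mean displacement, so that $\mu:=h(\m)>0$. Our principal estimate is the following.

\begin{theorem}\label{t.tail}
For every $d\ge2$, $p\in(p_c,1)$, $\vec\ell$ and $\lambda>0$, there is a continuous $\G$-periodic function $\Psi:\R\to(0,\infty)$ such that
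\[
\hP[\tau>t]=\big(\Psi(\beta^{-1}\log t)+o(1)\big)\,t^{-\gamma}\qquad\text{as }t\to\infty .
\]
\end{theorem}

Let $\overline\Psi$ be the mean of $\Psi$ over a period. The next theorem completes the phase diagram.

\begin{theorem}\label{t.crit}
The velocity is non-zero if and only if $\lambda<\lambda_c$. At $\lambda=\lambda_c$,
\[
\frac{\log n}{n}\,X_n\longrightarrow \m/\overline\Psi\qquad\text{in $\PP$-probability.}
\]
\end{theorem}

Define a L\'evy measure on $(0,\infty)$ by $\nu(x,\infty)=x^{-\gamma}\Psi(\beta^{-1}\log x)$. For $\gamma<1$, let $S$ be the driftless subordinator with this L\'evy measure. For $1<\gamma<2$, let $S$ be the centred L\'evy process with this L\'evy measure and no Gaussian part. The process $S$ is $\gamma$-stable when $\vec\ell$ is irrational, and semi-stable in general.

\begin{theorem}\label{t.limit}
Let $r\to\infty$, through all real values if $\vec\ell$ is irrational and through the geometric sequence $e^{\beta\G}$ if $\vec\ell$ is rational. The following hold under $\PP$.
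\begin{enumerate}
\item If $\gamma<1$, then $(r^{-\gamma}X_{\lfloor rt\rfloor})_{t\ge0}$ converges in law, locally uniformly, to $(\m\,S^{-1}(t))_{t\ge0}$. For every $\vec\ell$, the whole sequence $n^{-\gamma}h(X_n)$ is tight in $(0,\infty)$.
\item If $1<\gamma<2$, then $\big(r^{-1}(X_{\lfloor r^\gamma t\rfloor}-r^\gamma tv)\big)_{t\ge0}$ converges in finite-dimensional distributions to $(-v\,S(t/\hE\tau))_{t\ge0}$.
\item If $\gamma=2$, then, for every $\vec\ell$ and as $n\to\infty$, $(X_n-nv)/\sqrt{n\log n}$ converges in law to $v$ times a centred normal variable of variance $\overline\Psi/\hE\tau$.
\end{enumerate}
\end{theorem}

\subsection{Earlier work}
As far as we know, the orders of magnitude above were previously available only up to factors $n^{o(1)}$. This is due to \cite{FH14} for $\gamma\le1$, and to Bowditch and Croydon \cite{BC} for $1<\gamma<2$. Limit laws are known on Galton--Watson trees \cite{BFGH,Ha} and for positive random conductances \cite{FK}. The critical rate $n/\log n$ was found in a one-dimensional percolation model by L\"ubbers and Meiners \cite{LM}. The distinction between rational and irrational directions was predicted in \cite{Ha,FH14}.

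For $d\ge3$, Fribergh and Hammond \cite{FH24,FH26} have developed a renewal theory for long finite clusters; see also Aoun and Khettabi \cite{AK}. They intend it for a study of the biased walk, which to our knowledge has not appeared. Our proof for $d\ge3$ takes as an input the mass gap of the preprint \cite{FH26}. For $d=2$, the corresponding input is the subcritical theory of Campanino and Ioffe \cite{CI}.

We borrow three further ideas. The use of an approximate renewal equation to find a tail is Goldie's \cite{Go}. The slab exploration in Section~\ref{s.perc3} goes back to \cite{CCN}. The comparison of two dual paths with non-crossing random walks is the theme of \cite{CIL}.

\subsection{Heuristic argument for the tail}
A walk that reaches a vertex $b$ deep in a trap $\cU$ stays for a nearly exponential time with mean $\pi(\cU)R(b)$, where $R(b)$ is the resistance from $b$ to the outside. This mean is of order $e^{\beta n}$ for a trap of depth $n$.

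For $d\ge3$, a trap is a thin tube made of independent pieces. Inserting a piece of height $H$ multiplies the mean by $e^{\beta H}$ and has almost no effect on the chance that the walk enters. This gives a renewal equation for the tail of $\tau$.

For $d=2$, a trap is bounded by two dual walls that must avoid each other, and its probability carries an extra factor $n^{-1/2}$. However, the walk falls in at a rate proportional to the width of the mouth, which is of order $n^{1/2}$. The two factors cancel exactly, because the width is nearly a martingale. The walk escapes around the tops of the two walls. These act as independent resistors in parallel, so the exponential tail factorizes.

\subsection{An open problem}
For rational $\vec\ell$, one expects $\Psi$ to be non-constant, so that the passage to a subsequence in Theorem~\ref{t.limit}(1,2) is necessary. We do not prove this. The question has no bearing on Theorem~\ref{t.crit} or Theorem~\ref{t.limit}(3).

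\subsection{Organization of the paper}
Section~\ref{s.not} collects notation and quoted results. Section~\ref{s.main} derives Theorems~\ref{t.crit} and~\ref{t.limit} from Theorem~\ref{t.tail}. Section~\ref{s.box} expresses the tail of $\tau$ through a single trap, and Section~\ref{s.ren} proves a renewal lemma. Theorem~\ref{t.tail} is proved in Section~\ref{s.3} for $d\ge3$ and in Section~\ref{s.2} for $d=2$. The percolation estimates are stated where they are needed and proved in Section~\ref{s.perc}.

\section{Notation}\label{s.not}

Constants $c,C$ may depend on $d,p,\vec\ell,\lambda$ and may change from line to line. After a lattice symmetry, we may assume that $a:=h(e_1)\ge\dots\ge h(e_d)\ge0$. We picture the bias as pointing downwards and call $h(x)$ the \emph{level} of $x$, so that deeper vertices have larger levels. The \emph{height} of a finite set is $\hgt G=\max_Gh-\min_Gh$. We write
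\[
\Phi(t)=\hP[\tau>t],\qquad u(s)=e^{\zeta s}\Phi(e^{\beta s}).
\]
Theorem~\ref{t.tail} says that $u(s)-\Psi(s)\to0$.

Let $T_A$ be the hitting time of $A$, and let $\Delta_r$ be that of $\{h\ge r\}$. Complete $\vec\ell$ to an orthonormal basis $\vec\ell,f_2,\dots,f_d$, and put $\Bx(r,r')=\{x:|h(x)|<r,\ |x\cdot f_i|<r'\}$. The \emph{front} of this box is $\{h\ge r\}$. We fix $\alpha=d+4$.

Let $K_r(x)$ be the open cluster of $x$ in $\{h\ge h(x)-r\}$. Its \emph{rim} is the set of its vertices with $h<h(x)-r+a$. We call $K_r(x)$ a \emph{pit} if it is finite and has a non-empty rim. In that case $K_j(x)$ is a pit for every $j\le r$. For $x\in K_\infty$, $K_r(x)$ is a pit if and only if $\BK(x)>r$.

\subsection{Electrical estimates}
We use \cite{LP} for electrical networks. Let $\Lambda$ be finite, with exit time $T$. Let $g(x,y)\pi(y)$ be the mean number of visits to $y$ before $T$ by the walk from $x$. Then $g$ is symmetric, and $R(y):=g(y,y)$ is the resistance from $y$ to $\Lambda^c$. We have
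\begin{equation}\label{e.green}
P^\omega_y[T_b<T]=\frac{g(y,b)}{R(b)}\le\frac{R(y)}{R(b)},\qquad 0\le R(b)-g(y,b)\le \operatorname{Res}(\Gamma),
\end{equation}
where $\operatorname{Res}(\Gamma)$ is the resistance of any open path $\Gamma\subset\Lambda$ from $y$ to $b$.

A simple open path in $\Lambda$ from $y$ with backtrack at most $r$ has resistance at most $C|\Lambda|e^{\beta r}/\pi(y)$. Hence, if every $y\in\Lambda\cap K_\infty$ is joined by such a path to a set $A\supset\Lambda^c$, then
\begin{equation}\label{e.time}
\max_{y\in\Lambda\cap K_\infty}E^\omega_yT_A\le C|\Lambda|^2e^{\beta r}.
\end{equation}
By the Markov property, $T_A$ then has an exponential tail on this scale.

\subsection{Regeneration times}\label{s.regen}
Let $D=\inf\{j:h(X_j)<0\}$. We quote two sets of facts.

\smallskip\noindent(R1) \cite[Section 2]{Sz}. There is an event $\mathcal O\subset\{0\in K_\infty\}$, determined by the edges with an endpoint in $\{h<0\}$, for which $\hP=\PP[\,\cdot\mid\mathcal O,D=\infty]$ is well defined. There are almost surely finite times $\tau_1<\tau_2<\cdots$ at which the walk reaches a new record level and never afterwards visits a smaller one. Under $\hP$ the blocks delimited by these times are independent and identically distributed. Under $\PP$ the blocks after $\tau_1$ have this same joint law. Each block increases the level by at least $a$.

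\smallskip\noindent(R2) \cite[Sections 4 and 7]{FH14}. For $r\in\N$, each of the following has probability at most $Ce^{-cr}$:
\begin{itemize}
\item under $\PP$, the walk leaves $\Bx(r,r^\alpha)$ other than through its front;
\item under $\hP$, the first block is not contained in $\Bx(r,r^\alpha)$;
\item under $\PP$, the event $\mathcal O\cap\{\Delta_r<D<\infty\}$.
\end{itemize}

\subsection{Necks and pieces}
For $d\ge3$, put $q=p$ and $\xi=\zeta$. For $d=2$, put $q=1-p$ and $\xi=\zeta/2$, and read this subsection in the dual lattice, where an edge is open if it crosses a closed primal edge.

An \emph{animal} $G$ is a finite connected subgraph. Its weight $w(G)$ is the probability that it is a cluster of percolation with parameter $q$. Sums over animals are taken modulo translation. An edge $[z,z+e_1]$ of $G$ is a \emph{neck} if $G$ has no other vertex in $\{h(z)\le h\le h(z)+a\}$. Deleting the necks cuts $G$ into \emph{pieces}. We call $G$ \emph{$N$-regular} if all its pieces have diameter at most $N$.

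The two sides of a neck are adjacent only through the neck. Therefore $\hat w=q(1-q)^{-2}w$ is multiplicative over pieces.

A \emph{bridge} is an animal with a unique top vertex and a unique deepest vertex. An \emph{arm} is an animal with a unique top vertex if $d\ge3$, and with a unique deepest vertex if $d=2$. We call this its \emph{initial} vertex. An arm with a neck can be written uniquely as $I\oplus A$: a neckless bridge $I$, then a neck, then an arm $A$. The \emph{displacement} of $I$ is the vector between the initial vertices of $I$ and $A$. It changes the level by $H(I)=\hgt I+a$ in absolute value. The displacements generate $\Z^d$, since the single vertex and the paths $0,e_1,e_1+e_j,2e_1+e_j$ are bridges.

\begin{proposition}\label{p.gap}
For some $c>0$, $\sum_{G\text{ neckless}}w(G)e^{\xi\hgt G+c\diam G}<\infty$. Moreover, $P^*(I)=\hat w(I)e^{\xi H(I)}$ is a probability law on neckless bridges.
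\end{proposition}

Let $F$ be the law of $H(I)$ under $P^*$. Decomposing into pieces gives two consequences. First,
\begin{equation}\label{e.arms}
ce^{-\xi r}\le\sum_{A\text{ arm},\ \hgt A\ge r}\hat w(A)\le Ce^{-\xi r}\qquad(r\ge0).
\end{equation}
Second, the cluster $\mathcal C$ of a given vertex satisfies
\begin{equation}\label{e.clus}
P[\,|\mathcal C|<\infty,\ \hgt\mathcal C\ge r,\ \mathcal C\text{ has a piece of diameter}\ge N\,]\le C(1+r)^Ce^{-\xi r-cN}\qquad(N\ge0).
\end{equation}
The polynomial factor accounts for the choices of the large piece and of the position of the vertex.

\begin{proposition}\label{p.bk}
We have $P_p[\BK(0)>r]\le C(1+r)^Ce^{-\zeta r}$.
\end{proposition}

\section{The proofs of the limit theorems}\label{s.main}

\begin{proof}[Proofs of Theorems~\ref{t.crit} and~\ref{t.limit}]
We assume Theorem~\ref{t.tail} and use the classical limit theorems for independent sums \cite{Fe,Wh}. The first block is finite and may be ignored. Let $k(t)=\max\{k:\tau_k\le t\}$. By (R2), the first $k$ blocks have diameter at most a power of $\log k$. Hence $X_n=(\m+o(1))k(n)$ almost surely.

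The mean $\hE\tau$ is finite exactly when $\gamma>1$. Thus $v=\m/\hE\tau$ is non-zero exactly when $\gamma>1$. If $\gamma=1$, then $\int_0^t\Phi\sim\overline\Psi\log t$ and $\Phi(t)=O(1/t)$. The weak law of large numbers gives $\tau_k/(k\log k)\to\overline\Psi$ in probability. Inverting this proves Theorem~\ref{t.crit}.

Along the stated values of $r$, we have $r^\gamma\Phi(rx)\to\nu(x,\infty)$ for every $x>0$. The bound $\Phi(t)\le Ct^{-\gamma}$ controls the small jumps. If $\gamma<1$, it follows that $r^{-1}\tau_{\lfloor r^\gamma\cdot\rfloor}$ converges in law to $S$ in the Skorokhod topology. As $S$ is strictly increasing, $r^{-\gamma}k(r\,\cdot)$ converges to $S^{-1}$ locally uniformly. Tightness of the whole sequence follows because $k$ is monotone and consecutive values of $r$ have bounded ratio. This proves (1).

If $\gamma>1$ and $k=k(n)$, then
\[
X_n-nv=(X_n-k\m)-v(n-\tau_k)-v(\tau_k-k\hE\tau).
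\]
The first term is $O(\sqrt n)$ in probability. The second is tight, because $\hE\tau<\infty$. Also $k(n)/n\to1/\hE\tau$. For $\gamma<2$, the centred sums converge to $S$ as processes, and $S$ is almost surely continuous at any fixed time. This gives (2). For $\gamma=2$, we have $\hE[\tau^2;\tau\le t]\sim2\overline\Psi\log t$. The centred sums divided by $(\overline\Psi k\log k)^{1/2}$ then converge to standard Brownian motion, which gives (3).
\end{proof}

\section{Exit time of a box}\label{s.box}

Let $n$ be a large real number. Put $l=(\log n)^2$ and $L=\lceil n^\theta\rceil$, where $\theta$ is a large constant fixed below. Define
\[
\Lambda=\Bx(L,2L^\alpha),\qquad\Lambda^\circ=\{x\in\Bx(L,\tfrac32L^\alpha):n^3\le h(x)\le L-n^3\},
\]
and let $T$ be the exit time of $\Lambda$. A quantity is \emph{negligible} if it is $O(e^{-\zeta n-cl^2})$. This property survives multiplication by any power of $n$.

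We work under $\Q=\PP[\,\cdot\mid\mathcal O,D>\Delta_{n^2}]$, which satisfies $\Q\le C\,P_p\times P_0^\omega$. By (R2), $\Q$ is negligibly far from $\hP$ in total variation. Outside a negligible event, the walk stays in $\Bx(L,L^\alpha)$ until $T=\Delta_L$. The advantage of $\Q$ is the following property.

\smallskip\noindent(Freshness) For $j\ge n^2$, the edges with both endpoints in $\{h\ge j\}$ form under $\Q$ an unconditioned percolation. It is independent of the other edges and of the walk up to $\Delta_j$.
\smallskip

A vertex $x$ is \emph{deep} if $\BK(x)>n-2l$. A \emph{trap} is a pair $(b,\cU)$ with the following two properties:
\begin{itemize}
\item $\cU$ is a connected open subgraph containing $b$, with $\diam\cU\le n^2$ and $\hgt\cU\le0.9n$;
\item every $y\in(\Lambda\cap K_\infty)\setminus\cU$ is joined to $\Lambda^c$ by an open path with backtrack at most $0.9n$.
\end{itemize}

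\begin{proposition}\label{p.red}
Let $\cA$ be a set of configurations, in each of which a trap $(b,\cU)$ is specified. Suppose that $P_p[\cA]\le e^{-\zeta n+Cl}$, and that it is negligibly likely that $\Lambda$ contains a deep vertex while $\cA$ fails. Put
\[
\Sigma(t)=E_\Q\Big[\one_\cA\one\{b\in\Lambda^\circ,\ T_b<T\}\exp\Big(-\frac t{R(b)\pi(\cU)}\Big)\Big].
\]
If $\theta$ is large, then, for $t=e^{\beta s}$ with $|s-n|\le l$, both $\frac\mu L\Q[T>t]$ and $\frac\mu L\Sigma(t)$ equal $\Phi(t)+O(n^{-3}t^{-\gamma})$.
\end{proposition}

\begin{proof}
The estimates below remain valid if $t$ is multiplied by a bounded factor.

\step{Step 1: An a priori bound.}
Take $t=e^{\beta n}$ for the moment. By (R2), a block lies in $\Bx(n^2,n^{2\alpha})$ except with probability $Ce^{-cn^2}$. Suppose that $\BK\le n-C\log n$ throughout this box, with $C$ large. By \eqref{e.time}, the walk then stays in the box for time $t$ with probability at most $e^{-n^2}$. Proposition~\ref{p.bk} now gives
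\begin{equation}\label{e.apr}
\Phi(t)\le C(\log t)^Ct^{-\gamma}\qquad(t\ge2),
\end{equation}
with $C$ independent of $\theta$.

\step{Step 2: From a block to the box.}
Let $k_\pm=\lfloor(1\pm L^{-1/4})L/\mu\rfloor$. By (R2), $\tau_{k_-}\le T\le\tau_{k_+}$ outside a negligible event. We have $\hP[\tau_{k_-}>t]\ge k_-\Phi(t)-k_-^2\Phi(t)^2$. The event $\tau_{k_+}>(1+1/L)t$ forces one block longer than $t$, or two longer than $t/(Lk_+)$. By \eqref{e.apr}, the terms involving two blocks are negligible. For large $\theta$, therefore,
\begin{equation}\label{e.sand}
\tfrac\mu L\Q[T>(1+1/L)t]-O(n^{-3}t^{-\gamma})\le\Phi(t)\le\tfrac\mu L\Q[T>t]+O(n^{-3}t^{-\gamma}).
\end{equation}

\step{Step 3: The exponential law.}
Fix $\omega\in\cA$ with $b\in\Lambda^\circ\cap K_\infty$, and put $\Theta=C|\Lambda|^2e^{0.9\beta n}$. By \eqref{e.time}, $T_b\wedge T$ has mean at most $\Theta$ from any starting point in $K_\infty$. Let $\bar T=E_b^\omega T=\sum_yg(b,y)\pi(y)$. Apply the second bound in \eqref{e.green} on $\cU$, and $g(b,y)\le R(y)$ elsewhere. This gives
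\[
|\bar T-R(b)\pi(\cU)|\le\Theta .
\]

From $b$, the time $T$ is the sum of a geometric number $J$ of independent excursions, each ending at $b$ or in $\Lambda^c$. The duration $\sigma$ of an excursion satisfies $E\sigma\le C\Theta$ and $E\sigma^2\le C\Theta E\sigma$. Wald's identities give
\[
\bar T=EJ\,E\sigma,\qquad E(T-JE\sigma)^2\le C\Theta\bar T .
\]
We may couple $J$ with a standard exponential variable $\mathcal E$ so that $E|J-\mathcal E\,EJ|\le C$. Then $E|T-\bar T\mathcal E|\le C(\Theta\bar T)^{1/2}$, and so $|P_b^\omega[T>t]-e^{-t/\bar T}|\le C(\Theta/\bar T)^{1/4}$. If $\bar T\le(\Theta t)^{1/2}$, both terms in this difference are at most $(\Theta/t)^{1/2}$. In all cases,
\[
P_b^\omega[T>t]=\exp\big(-t/(R(b)\pi(\cU))\big)+O(e^{-cn}).
\]

\step{Step 4: Conclusion.}
If $\Lambda$ has no deep vertex, then \eqref{e.time} shows that $T>t$ has probability at most $\exp(-e^{cl})$. So we may restrict to $\cA$, where quenched errors $O(e^{-cn})$ are negligible. By Step 3 and the Markov property at $T_b$, the case $b\in\Lambda^\circ$ contributes $\Sigma(t)$ to $\Q[T>t]$, up to a negligible error.

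Suppose that $b\notin\Lambda^\circ$. The mean time spent outside $\cU$ before $T$ is at most $\Theta$. Up to a negligible event, $T>t$ therefore forces the walk to spend time $t/2$ at levels in $[0,2n^3]\cup[L-2n^3,L]$. This time is spent in blocks that start at levels in $[0,2n^3]\cup[L-3n^3,L]$. There are at most $Cn^3$ such blocks, and each is independent of its starting point. The probability is thus at most $Cn^3\Phi(ct/n^3)\le n^Ct^{-\gamma}$, with $C$ independent of $\theta$.

We have shown that $\Q[T>t]=\Sigma(t)+O(Ln^{-3}t^{-\gamma})$ for large $\theta$. Finally,
\[
|\Sigma((1+1/L)t)-\Sigma(t)|\le C\Sigma(t/2)/L\le n^Ct^{-\gamma}
\]
by \eqref{e.apr} and \eqref{e.sand}. The proposition follows from \eqref{e.sand}.
\end{proof}

\section{A renewal lemma for arms}\label{s.ren}

We use the key renewal theorem \cite[Chapter XI]{Fe} in the following form.

\smallskip\noindent(KR) Let $0\le U(s)\le Ce^{cs}$ on $\R$, and let $U$ have at most countably many discontinuities. If $U(s)-U*F(s)=O(s^{-2})$ as $s\to\infty$, then $U(s)-U_\infty(s)\to0$ for a bounded $\G$-periodic function $U_\infty$.
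\smallskip

Indeed, $\psi=U-U*F$ is directly Riemann integrable, $U=\sum_j\psi*F^{*j}$, and the support of $F$ generates $\G$.

Suppose that each arm $A$ carries a random variable $\cR(A)$, and put
\[
\phi(A,s)=E\exp\big(-e^{\beta s}/\cR(A)\big),\qquad V(s)=e^{\xi s}\sum_A\hat w(A)\phi(A,s).
\]

\begin{lemma}\label{l.ren}
Assume the following.
\begin{enumerate}
\item $ce^{\beta\hgt A}\le\cR(A)\le C|A|e^{\beta\hgt A}$.
\item If $I\oplus A$ has height $\rho$ and is $2\rho^{1/4}$-regular, then
\[
\sup_s|\phi(I\oplus A,s)-\phi(A,s-H(I))|\le Ce^{-c\rho^{1/4}}.
\]
\end{enumerate}
Then $V$ is bounded and Lipschitz, $V\ge c$ on $[0,\infty)$, and $V(s)-V*F(s)=O(e^{-cs^{1/4}})$. Moreover, $V(s)-V_\infty(s)\to0$ for a positive, Lipschitz, $\G$-periodic function $V_\infty$.
\end{lemma}

\begin{proof}
Since $\hat w$ is multiplicative,
\begin{align*}
e^{-\xi s}(V-V*F)(s)={}&\sum_{G\text{ neckless arm}}\hat w(G)\phi(G,s)\\
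&+\sum_{G=I\oplus A}\hat w(G)\big(\phi(G,s)-\phi(A,s-H(I))\big).
\end{align*}
We divide the arms $G$ into four classes.
\begin{itemize}
\item Those of diameter above $s^2$ have total weight $O(e^{-cs^2})$.
\item For any other $G$ of height below $s-(\log s)^2$, both values of $\phi$ are at most $\exp(-e^{c(\log s)^2})$, by (1).
\item Of the rest, those that are not $s^{1/4}$-regular or have height above $2s$ have total weight $O(e^{-\xi s-cs^{1/4}})$, by \eqref{e.clus}.
\item The remaining arms have total weight $O(e^{-\xi s+\xi(\log s)^2})$, and (2) applies to them.
\end{itemize}
This bounds $V-V*F$. As $V(s)\le Ce^{\xi s}$, (KR) applies, and $V$ is bounded. The lower bound follows from (1) and \eqref{e.arms}. Finally, $|V'(s)|\le CV(s)+CV(s-1)$.
\end{proof}

\section{The tail of the regeneration time for $d\ge3$}\label{s.3}

We need the following percolation estimate.

\begin{lemma}\label{l.typ}
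Outside an event of probability $O(e^{-\zeta n-c\sqrt n})$, the following hold for all $x,y$ within distance $n^3$ of $\Lambda$.
\begin{enumerate}
\item $K_r(x)$ is not a pit for any $r\ge n+\sqrt n$.
\item If $r\ge n-3l$ is an integer and $K_r(x)$ is a pit, then $K_j(x)$ is $\sqrt n$-regular for some $j\in[r-\sqrt n,r]$.
\item $K_{n-2\sqrt n}(x)$ and $K_{n/10}(y)$ are not disjoint pits.
\end{enumerate}
\end{lemma}

Let $\cA$ be the event that these properties hold and $\Lambda$ contains a deep vertex. By Proposition~\ref{p.bk}, it meets both probability requirements of Proposition~\ref{p.red}.

\subsection{Heads and gates}
Call $b$ a \emph{head} if $K_0(b)$ is finite and meets $\{h\le h(b)+a\}$ exactly in $\{b,b+e_1\}$. Its \emph{tail} $\cT_b=K_0(b)\setminus\{b\}$ is then an arm, attached to the rest of the configuration only by the edge $[b,b+e_1]$. The event that $b$ is a head with tail $A$ depends only on edges inside $\{h\ge h(b)\}$. Its probability is a fixed constant times $\hat w(A)$.

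Put $\cR(\cT_b)=e^{-\beta h(b+e_1)}\pi(\cT_b)$. This is a deterministic function of the arm. It satisfies the hypotheses of Lemma~\ref{l.ren}, since $\cR(I\oplus A)=e^{\beta H(I)}(\cR(A)+O(|I|))$.

A head $b$ is a \emph{gate} if $K_{n/3}(b)$ is finite and meets $\{h\ge h(b)\}$ only in $K_0(b)$. A gate $b$ is \emph{first} if there is no gate $b'$ with $b\in\cT_{b'}$ and $h(b')\ge h(b)-n/3$.

Let $\omega^b$ consist of the open edges with an endpoint in $\{h<h(b)\}$. Given that $b$ is a head, whether it is a first gate depends only on $\omega^b$. Indeed, the gate property is read from $\omega^b$. Any candidate $b'$ then lies in the finite graph $K_{n/3}(b)$, and the shape of $\cT_b$ does not affect whether $b'$ is a gate.

\begin{lemma}\label{l.gate}
On $\cA$, there is exactly one first gate $b$ whose tail contains a deep vertex of $\Lambda$. With $\cU=K_0(b)$, the pair $(b,\cU)$ is a trap. Moreover:
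\begin{itemize}
\item $n/3\le\BK(b)\le n/3+3\sqrt n$ and $\diam K_{n/4}(b)\le n^2$;
\item $\BK(y)\le n/10$ for every $y\in\Lambda\setminus\cU$ with $h(y)\ge h(b)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x\in\Lambda$ be deep, and put $h_*=h(x)-\BK(x)$. By Lemma~\ref{l.typ}(2), there is a $\sqrt n$-regular pit $K=K_j(x)$ with $\BK(x)-\sqrt n-1\le j<\BK(x)$. By Lemma~\ref{l.typ}(1), $\BK(x)\le n+\sqrt n$ and $K$ extends at most $4\sqrt n$ below $x$. In particular, $\diam K\le n^2$.

The gates whose tails contain $x$ are linearly ordered by inclusion of tails. Each has level greater than $h_*+n/3$, because $K_{n/3}$ is finite at a gate. On the other hand, suppose that $[z,z+e_1]$ is a neck of $K$ with $h_*+n/3+\sqrt n+1\le h(z)\le h(x)-a$. Then $z$ is such a gate. Necks occur in every interval of levels of length $\sqrt n+2$ spanned by $K$. So the uppermost such gate $b$ has $h(b)-h_*\in[n/3,n/3+3\sqrt n]$. It is first, and no other gate whose tail contains $x$ is first.

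We have $\BK(b)=h(b)-h_*$ and $\cU\subset K_{n/4}(b)\subset K$. In particular, $\hgt\cU\le0.9n$.

Let $y\in(\Lambda\cap K_\infty)\setminus\cU$. Suppose first that $h(y)\ge h(b)$. The pit $K$ has a neck with levels strictly between $h(b)-n/3$ and $h(b)$. All of $K$ below this neck lies in $K_{n/3}(b)$. Since $b$ is a gate, $y\notin K$. Hence $K_{n/10}(y)$, which lives in a smaller half-space than $K$, is disjoint from $K$. Lemma~\ref{l.typ}(3) gives $\BK(y)\le n/10$.

Suppose next that $h(y)<h(b)$. If $K_{n/2}(y)$ were a pit, it would meet $K$, by Lemma~\ref{l.typ}(3). It would then contain the cluster of $x$ in $\{h\ge h_*\}$, which is infinite. So $\BK(y)\le n/2$.

Thus $(b,\cU)$ is a trap. Every deep vertex of $\Lambda$ lies in $\cT_b$, and this gives uniqueness.
\end{proof}

\subsection{Proof of Theorem~\ref{t.tail} for $d\ge3$}\

\step{Step 1: Separating the tail from the past.}
Let $R^-(z)$ be the resistance in $\omega^z$ from $z$ to $\Lambda^c\cup(\{h\ge h(z)\}\setminus\{z\})$. Put $Z_z=e^{\beta h(z+e_1)}R^-(z)$. For $z\in\Lambda^\circ$, define
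\[
\mathcal X_z=\one\{z\text{ is a first gate},\ X_{\Delta_{h(z)}}=z,\ Z_z\le e^{\beta n/2}\}\exp\Big(-\frac t{Z_z\cR(\cT_z)}\Big).
\]
We claim that $\Sigma(t)-E_\Q\sum_z\mathcal X_z$ is negligible.

Work on $\cA$, with $b\in\Lambda^\circ$, and let $O=\Lambda^c\cup(\{h\ge h(b)\}\setminus\cU)$. The edges that leave $K_{n/4}(b)$ form a cutset, so $R(b)\ge c|\Lambda|^{-1}e^{\beta(n/4-h(b))}$. By Lemma~\ref{l.gate}, $R(y)\le C|\Lambda|e^{\beta(n/10-h(b))}$ for $y\in O\cap K_\infty$. For such $y$, \eqref{e.green} gives
\[
P^\omega_y[T_b<T]=g(y,b)/R(b)\le e^{-cn}.
\]
This has two consequences. At time $\Delta_{h(b)}$ the walk is at $b$ or in $O$, so the event $\{T_b<T\}$ may be replaced by $\{X_{\Delta_{h(b)}}=b\}$. Also $R^-(b)$ is the resistance from $b$ to $O$, so
\[
0\le R(b)-R^-(b)=E^\omega_b\,g(X_{T_O},b)\le e^{-cn}R(b).
\]
The bound on $\BK(b)$ gives $Z_b\le e^{\beta n/2}$, and it shows that $\pi(b)$ may be dropped from $\pi(\cU)$. Thus $\Sigma(t)$ is negligibly far from $E_\Q[\one_\cA\one\{b\in\Lambda^\circ\}\mathcal X_b]$.

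It remains to discard the other terms. Tails of diameter above $n^2$ are negligibly likely. Let $z\in K_\infty\cap\Lambda^\circ$ be any other head, and let $x'$ be a deepest vertex of $\cT_z$. Then
\[
Z_z\cR(\cT_z)\le R(z)\pi(\cT_z)\le C|\Lambda|^2e^{\beta\BK(x')}.
\]
If $x'$ is not deep, then $\mathcal X_z\le\exp(-e^{cl})$. If $x'$ is deep, then $\cA$ holds outside a negligible event, and $\mathcal X_z=0$ unless $z=b$. This proves the claim.

\step{Step 2: The renewal equation.}
Apply freshness at level $h(z)$, and sum over the possible tails. With Proposition~\ref{p.red}, this gives
\begin{equation}\label{e.conv}
u(s)=\int V(s-x)\,\mathsf T_n(dx)+O(n^{-3})\qquad(|s-n|\le l).
\end{equation}
Here $\mathsf T_n$ is a finite measure on $(-\infty,n/2]$ that does not depend on $s$. It is the intensity of $\beta^{-1}\log Z_z$ under the conditions on the past that appear in $\mathcal X_z$, weighted by a constant times $Z_z^\gamma/L$.

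Since $V\ge c$ on $[0,\infty)$, the mass of $\mathsf T_n$ is at most $C(u(n)+1)$. By \eqref{e.apr}, this is at most $n^C$. Convolve \eqref{e.conv} with $F$, noting that $F(l,\infty)\le Ce^{-cl}$. Lemma~\ref{l.ren} then gives
\[
u(n)-u*F(n)=O(n^{-3}).
\]
By (KR), $u-\Psi\to0$ for a bounded $\G$-periodic function $\Psi$. The masses of the $\mathsf T_n$ are therefore bounded, and \eqref{e.conv} shows that $\Psi$ is Lipschitz.

\step{Step 3: Positivity.}
Concatenate independent $P^*$-pieces until the height first exceeds $n$. The overshoot is tight. The resistance across the resulting bridge, normalized at its top level, is at most $C\sum_i|I_i|e^{-\beta a(i-1)}$, which has finite mean. So there is a family of bridges of total weight at least $ce^{-\zeta n}$ with height in $[n,n+C]$, diameter at most $n^2$ and normalized resistance at most $C$.

Suppose that a head $z$ has such a tail. From $z$, the walk reaches the bottom of the tail with probability at least $c$. Each excursion from the bottom then reaches $z$ with probability at most $Ce^{-\beta n}$. So, with probability at least $c$, the walk spends more than $e^{\beta n}$ steps in the tail.

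Thick slabs orthogonal to $\vec\ell$ percolate (see Section~\ref{s.perc3}). Fix a large integer $J$. For $j\in3J\N\cap[n^3,L/2]$, put $Y=X_{\Delta_j}$ and $z=Y+Je_1$. Call $j$ \emph{successful} if:
\begin{itemize}
\item $Y$ is connected to infinity in $\{h(Y)\le h<h(z)\}$;
\item the segment from $Y$ to $z$ is open, and $z$ is a head with a tail in the above family;
\item the walk follows this segment and then spends more than $e^{\beta n}$ steps in the tail before returning to $z$.
\end{itemize}
By freshness, this has probability at least $ce^{-\zeta n}$. A successful head has $\BK(z)\le Ja$, so the tails of two successes are disjoint. By Lemma~\ref{l.typ}(3), two successes are negligibly likely. Hence $\Q[T>e^{\beta n}]\ge cLe^{-\zeta n}$, and Proposition~\ref{p.red} gives $\Psi\ge c$. \qed

\section{The tail of the regeneration time for $d=2$}\label{s.2}

\subsection{Forks}
The \emph{contour} of a dual animal is the closed primal walk that follows the boundary of its unbounded face. If the animal is a dual cluster, the contour is open.

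An \emph{$N$-fork} is a dual animal made of a connected \emph{foot} of diameter at most $N$ and two disjoint $N$-regular arms, its \emph{walls}. Each wall is joined to the foot by the $e_1$-edge below its initial vertex. Our walls will be much taller than $N$, so there is a left wall and a right wall. Their tops divide the contour into an inner and an outer arc. The \emph{root} is the deepest vertex of the inner arc, with ties broken lexicographically. The \emph{elevation} of a point $x$ is $y(x)=h(\text{root})-h(x)$. Each piece of a wall rises by at least $a$, so the part of a fork up to elevation $j$ lies within distance $O(N(j+N))$ of the root.

Choose $\kappa$ so that the linear form $\chi(x)=x_2-\kappa h(x)$, applied to the displacement of a $P^*$-piece, has mean zero. Its variance is positive, since the displacements generate $\Z^2$. The \emph{tip} of a wall is the vertex $z-e_1$, where $z$ is the top vertex of the wall (the lexicographically first, if there are several). We write $\gap(W)$ for the value of $\chi$ at the right tip minus its value at the left tip.

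With $N=l^2$, let $\cA$ be the event that exactly one dual cluster within distance $n^3$ of $\Lambda$ has diameter above $N$, and that it is an $N$-fork whose walls end at elevations in $[n-3l,n+2N]$.

\begin{lemma}\label{l.fork}
It is negligibly likely that $\Lambda$ contains a deep vertex while $\cA$ fails.

Next, let $k$ be large, let $\frac12\le N/(\log k)^4\le2$, and let $k_1,k_2\in[k-1,3k]$. Consider the $N$-forks $W$ rooted at $0$ whose walls end at elevations in $[k_1,k_1+1)$ and $[k_2,k_2+1)$. Give each the mass $w(W)e^{\xi(k_1+k_2)}$.
\begin{enumerate}
\item Their total mass is at most $k^{-1/2+o(1)}$.
\item Suppose that $|k_1-k_2|\le2N$. Restrict to the forks whose walls come within distance $3k^{1/10}$ of each other at an elevation above $k/3$. The integral of $|\gap(W)|$ over these is at most $k^{-2/5+o(1)}$.
\item The forks that are not $N/2$-forks have total mass at most $e^{-cN}$.
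\end{enumerate}
\end{lemma}

A \emph{base of elevation $k$} is an $N$-fork $B$ rooted at $0$ with the following properties: its walls are bridges, its tips $z_1,z_2$ have elevation at least $k$, and the last piece of each wall starts below elevation $k$. Let $\cB_k$ be the set of these. A fork whose walls rise above $k+N+2$ splits uniquely as $B\oplus(A_1,A_2)$, where $B\in\cB_k$ and $A_i$ is an arm with initial vertex $z_i$. Put
\[
w^*(B)=w(B)e^{\xi(y(z_1)+y(z_2))}.
\]
Lemma~\ref{l.fork}(1) gives $\sum_{B\in\cB_k}w^*(B)\le k^{-1/2+o(1)}$.

\step{Good configurations.}
Conditionally on a given animal $W$ being a dual cluster, $\omega$ is obtained from an unconditioned configuration $\omega_0$ by resetting the edges that cross $W$ or its boundary. Call $\omega_0$ \emph{$N$-good} in a finite region $\Gamma$ if both of the following hold.
\begin{itemize}
\item Every dual cluster that meets $\Gamma$ has diameter at most $N$.
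\item For every integer $r\ge N$ and every $x\in\Gamma$ connected to the outside of $x+\Bx(r,r^6)$, the walk from $x$ leaves this box through its front with probability at least $1-e^{-cr}$.
\end{itemize}
By (R2), Markov's inequality and the exponential decay of the diameter of finite clusters, this fails with probability at most $C|\Gamma|e^{-cN}$.

\step{Descending paths.}
Let the dual cluster $W$ be an $N$-regular arm or an $N$-fork, and suppose that the other dual clusters nearby have diameter at most $N$. Let $x$ be a vertex that is not enclosed by a dual circuit. Follow the ray $x+\N e_1$. When the next edge is closed, we are on the contour of a dual cluster.
\begin{itemize}
\item If this cluster is not $W$, follow its contour to the last vertex of the ray on it, and resume.
\item If it is $W$, follow the contour downwards, piece by piece. On the inner arc of a fork, stop at the root. Otherwise, continue to the deepest vertex of the contour, and resume in the direction $e_1$.
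\end{itemize}
This \emph{descending path} is open, has backtrack $O(N)$, and stays on its own side of each wall.

\subsection{The resistance around an arm}
Let $A$ be an arm of height $\rho$. Measure coordinates and normalize conductances from its initial vertex. If $\rho$ is less than a large constant, or if $A$ is not $\rho^{1/3}$-regular, put $\cR(A)=e^{\beta\rho}$.

Otherwise, condition on $A$ being a dual cluster. Let $Q(A)$ be the network of open edges with an endpoint in
\[
\{-\rho^3\le h<0,\ |x_2|\le\rho^{13}\}.
\]
Its vertices with $h\ge0$ are \emph{terminals}, left or right according to the sign of $x_2$. Define $\cR(A)$ as the resistance in $Q(A)$ between the left and the right terminals.

No edge of $Q(A)$ crosses a dual edge incident to a vertex with $h\ge a$. So the law of $Q(A)$ is unchanged if we attach more to $A$ below a neck, provided that what we attach lies in $\{h\ge a\}$ or is far from $Q(A)$.

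\begin{lemma}\label{l.lip}
The variables $\cR(A)$ satisfy the hypotheses of Lemma~\ref{l.ren}.

Moreover, let $N=l^2$ and $k=n-N^4$. Let $W=B\oplus(A_1,A_2)$ be a fork as in $\cA$, translated to have root $b\in\Lambda^\circ$, with $B\in\cB_k$ and $\gap(B)>n^{1/10}$. If $\omega_0$ is $N$-good within distance $n^3$ of $\Lambda$, then
\begin{equation}\label{e.par}
\frac1{R(b)}=(1+O(e^{-cN}))\sum_{i=1,2}\frac{e^{\beta h(z_i)}}{\cR(A_i)}.
\end{equation}
\end{lemma}

\begin{proof}
The contour of $A$ joins the two sets of terminals, which gives $\cR(A)\le C|A|e^{\beta\rho}$. The edges that cross the dual ray going up from the top of $A$ form a cutset, which gives $\cR(A)\ge ce^{\beta\rho}$.

For the other claims, let $A$ be $N$-regular with $\rho\ge N^3$, and let $\omega_0$ be $N$-good in a region $\Gamma\supset Q(A)$ with $|\Gamma|\le e^N$. We make two observations.

\step{Potentials.}
Let $f$ be the potential in $Q(A)$ that equals $0$ on the left terminals and $1$ on the right ones. Its energy is $1/\cR(A)$. Consider a vertex $x$ with $h(x)\ge-\rho^2/2$ that lies within distance $1$ of one of the lines $x_2=\pm\rho^{13}/2$ and whose cluster is large enough to leave $x+\Bx(r,r^6)$, where $r=\lceil\rho^2\rceil$. This box misses $A$. By goodness, $f(x)$ is within $e^{-c\rho^2}$ of $1$ on the right line, and of $0$ on the left line.

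Reset $f$ to these constants beyond the two lines, and then to $0$ on $\{h<-\rho^2/2\}$. On the clusters that carry current, this increases the energy by at most $|\Gamma|e^{-c\rho^2}$. The new function extends by constants to a larger network.

\step{Flows.}
The unit current in $Q(A)$ has energy $\cR(A)$. A terminal that carries current is not enclosed by a dual circuit, so it has a descending path. This path has resistance at most $|\Gamma|e^{CN}$. Route the current onwards along these paths. What is added on each side is a convex combination of unit flows along paths. Hence the square root of the energy increases by at most $2(|\Gamma|e^{CN})^{1/2}$.

\medskip
Both errors are of relative size $O(e^{-c\rho})$. To verify hypothesis (2) of Lemma~\ref{l.ren}, use the same $\omega_0$ for $A$ and $I\oplus A$, and take $N=2\hgt(I\oplus A)^{1/4}$. Then $Q(A)\subset Q(I\oplus A)$, with a lateral margin of at least $\rho^{12}$. Extend the potential below level $0$ by $0$ to the left of the wall and by $1$ to its right. Extend the flow to the terminals of $Q(I\oplus A)$. The Dirichlet and Thomson principles give
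\[
\cR(I\oplus A)=e^{\beta H(I)}\cR(A)(1+O(e^{-c\rho})),
\]
except with probability $\rho^Ce^{-cN}$. This proves (2).

For \eqref{e.par}, note that both arms have height $N^4+O(N)$ and that the two networks are disjoint. Use the two potentials, each oriented to equal $1$ on the inner side. Extend them by $1$ between the walls, up to a cut that joins the tops of the two regions where they were kept, and by $0$ elsewhere. This cut has at most $n^2$ edges, each of normalized conductance at most $e^{-c\rho^2}$. The Dirichlet principle gives the upper bound in \eqref{e.par}.

For the lower bound, combine the two flows with weights proportional to the two terms of the sum. Descending paths lead from the inner terminals to $b$, and from the outer terminals to $\Lambda^c$. Thomson's principle completes the proof.
\end{proof}

From now on, $V$ and $V_\infty$ are the functions that Lemma~\ref{l.ren} associates with these variables.

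\subsection{The gap martingale}
Starting from two tips, repeatedly attach an independent $P^*$-piece at the tip of lower elevation, ignoring any collisions. The gap $\Xi_m$ after $m$ steps is a martingale. Its increments have exponential tails and a constant positive conditional variance $\varsigma^2$. Apply optional stopping to $\Xi_m$ and $\Xi_m^2-\varsigma^2m$ at the exit from $[0,\sqrt M]$, or at time $M$ if this is earlier. The overshoot is bounded by the largest of $M$ increments, and we obtain the gambler's ruin bound
\begin{equation}\label{e.ruin}
P^*[\,\Xi_m\ge0\text{ for all }m\le M\,]\le C(\Xi_0+\log M)M^{-1/2}\qquad(\Xi_0\ge0,\ M\ge2).
\end{equation}

Given that $B\in\cB_k$ is a dual cluster, put $\Pi=\pi(K_{k/2}(0))$. This pit lies between the walls and no deeper than the root, so $c\le\Pi\le N^C$. For a bounded Lipschitz function $f$, define
\[
M_k(f)=\sum_{B\in\cB_k}w^*(B)\gap(B)^+\,E\big[\Pi^\gamma f(\beta^{-1}\log\Pi)\,\big|\,B\big].
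\]
We take $N=(\log k)^4$ in the definition of $\cB_k$. By Lemma~\ref{l.fork}(3), changing $N$ by a factor close to $1$ changes $M_k(f)$ by $O(e^{-cN})$.

\begin{lemma}\label{l.mart}
As $k\to\infty$, $M_k(f)$ converges to a limit $M_\infty(f)$, uniformly over $f$ with bounded supremum and Lipschitz norms. Moreover, $M_\infty(1)>0$.
\end{lemma}

\begin{proof}
\step{Step 1: Convergence.}
Let $k\le k'\le2k$, and use the same $N$ for both. In a good configuration, descending paths show that every vertex of $K_{k'/2}(0)\setminus K_{k/2}(0)$ has elevation at least $k/2-CN$. So, in $M_{k'}(f)$, we may replace $K_{k'/2}(0)$ by $K_{k/2}(0)$, with an error $O(e^{-cN})$. The conditional expectation for $B'\in\cB_{k'}$ then depends only on the truncation $B\in\cB_k$ of $B'$. It is at most $k^{o(1)}$.

Given $B$, attach pieces until both tips have elevation at least $k'$. Abort if the gap is ever at most $k^{1/10}$, including at the start, or if a piece has diameter above $N$. If we do not abort, the walls stay far apart. The result is then some $B'\in\cB_{k'}$, and $w^*(B')/w^*(B)$ is its $P^*$-probability. Optional stopping gives
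\[
E^*[\gap(B');\text{ not aborted}]=\gap(B)^++O(k^{1/10}).
\]
Summed over $B$, these errors amount to $k^{1/10-1/2+o(1)}$.

Any $B'\in\cB_{k'}$ that is not produced in this way has walls that come within $3k^{1/10}$ of each other above elevation $k'/3$. By Lemma~\ref{l.fork}(2), these contribute $k^{-2/5+o(1)}$. Thus
\[
|M_{k'}(f)-M_k(f)|\le k^{-2/5+o(1)},
\]
which is summable over dyadic scales.

\step{Step 2: Positivity.}
Fix a large $k_0$. Let $B_0\in\cB_{k_0}$ be a V-shaped dual path with pieces of bounded size and $\Xi_0=\gap(B_0)\ge\sqrt{k_0}$. Attach pieces to it. Abort at step $m$ if $\Xi_m\le(m+k_0)^{1/10}$, or if the new piece has diameter above $(\log(m+k_0))^2$. Until we abort, the walls stay apart. When both tips pass elevation $k\ge2k_0$, we obtain an element of $\cB_k$.

Abortions caused by large pieces contribute $o(\Xi_0)$ to the expected gap at abortion, as $k_0\to\infty$. By \eqref{e.ruin}, the other abortions contribute at most
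\[
Ck_0^{1/10}+C\sum_{M\in\{k_0,2k_0,4k_0,\dots\}}M^{1/10}(\Xi_0+\log M)M^{-1/2}=o(\Xi_0).
\]
For large $k_0$, optional stopping therefore gives $M_k(1)\ge c\,w^*(B_0)\,\Xi_0/2$ for all $k\ge2k_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.tail} for $d=2$}
Put $t=e^{\beta n}$, $N=l^2$ and $k=n-N^4$.

\step{Step 1: The trap.}
On $\cA$, let $W$ be the fork, let $b$ be its root, and put $\cU=K_{k/2}(b)$. The descending path from a vertex of $(\Lambda\cap K_\infty)\setminus\cU$ either leaves $\Lambda$ or reaches $b$. In the second case, the vertex has elevation at least $k/2-CN$. We may then continue along the contour, over a wall and out, with a total backtrack below $0.9n$. So $(b,\cU)$ is a trap. By Lemma~\ref{l.fork}, Proposition~\ref{p.red} applies.

We expand $\Sigma(t)$ as a sum over $W$. Given $W$, we may assume that $\omega_0$ is $N$-good within distance $n^3$ of $\Lambda$, or drop this assumption, at a negligible total cost. Goodness implies $\cA$.

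Let $y_*$ be the elevation at which the shorter wall ends, and put $\Pi=e^{-\beta h(b)}\pi(\cU)$. The edges leaving $K_{y_*-2}(b)$ form a cutset, and the contour over the shorter wall provides a path. Hence
\[
cn^{-2}e^{\beta y_*}\le e^{\beta h(b)}R(b)\le N^Ce^{\beta y_*}.
\]
As $\Pi\le N^C$, the exponential in $\Sigma(t)$ is at most $e^{-N^2}$ unless $y_*\ge n-C\log N$. By Lemma~\ref{l.fork}(1), the forks rooted at a given vertex with $y_*\ge n-C\log N$ have total weight at most
\begin{equation}\label{e.tot}
n^{-1/2+o(1)}e^{-\zeta n}.
\end{equation}

\step{Step 2: Entering the fork.}
Write $W=B\oplus(A_1,A_2)$, with $B$ a translate of an element of $\cB_k$ and with tips $z_1,z_2$. Let $j=j(b)$ be the integer such that
\[
ja\le h(b)-n-N^{13}<(j+1)a,
\]
and put $Y=X_{\Delta_{ja}}$. The fork, its boundary and the networks $Q(A_i)$ all lie in $\{h\ge ja\}$.

Suppose that the second coordinate $Y_2$ differs by more than $n^{1/20}$ from those of both tips. With $r=\lceil2N^{13}\rceil$, the box $Y+\Bx(r,r^6)$ misses $W$ and its boundary. With probability $1-e^{-cN}$, the walk leaves this box through its front. It does so at a vertex that is at least $N^{13}/2$ deeper than the tops of both walls. This vertex is between the walls exactly when $Y_2$ is between the tips.

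The descending path from this vertex has resistance at most $e^{-cN}R(b)$. It leads to $b$ if the vertex is between the walls, and to $\Lambda^c$ otherwise. By \eqref{e.green}, the conditional probability of $\{T_b<T\}$ is therefore
\[
\one\{Y_2\text{ is between the tips}\}+O(e^{-cN}).
\]

Fix $j$ and the shape of $W$. Each column $\{x_2=\text{const}\}$ contains exactly one $b$ with $j(b)=j$. By freshness, $Y$ is independent of the event that the translate of $W$ rooted at $b$ is a dual cluster, and of the variables $\Pi$, $\cR(A_1)$ and $\cR(A_2)$. The number of columns for which $Y_2$ is between the tips is $\gap(B)+O(N)$. The number for which it is near a tip is $O(n^{1/20})$. There are $L/a+O(n^3)$ relevant values of $j$.

By \eqref{e.tot}, the uncertain columns and the forks with $\gap(B)\le n^{1/10}$ together contribute at most $Ln^{-2/5+o(1)}e^{-\zeta n}$ to $\Sigma(t)$.

\step{Step 3: Summing over the arms.}
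When $\gap(B)>n^{1/10}$, the two arms can be chosen independently of each other, and $w(W)=w(B)\hat w(A_1)\hat w(A_2)$. Given $W$, the variables $\Pi$, $\cR(A_1)$ and $\cR(A_2)$ depend on disjoint sets of edges. By \eqref{e.par}, up to an error $O(e^{-cN})$,
\[
\exp\Big(-\frac t{R(b)\pi(\cU)}\Big)=\prod_{i=1,2}\exp\Big(-\frac{e^{\beta s_i}}{\cR(A_i)}\Big),\qquad s_i=n-y(z_i)-\beta^{-1}\log\Pi .
\]
Here $s_i=N^4+O(N)$.

The arms that occur are those that are $N$-regular and end at elevations in $[n-3l,n+2N]$. The others contribute $O(e^{-\xi s_i-cN})$ to $\sum_A\hat w(A)\phi(A,s_i)$, by \eqref{e.clus} and hypothesis (1) of Lemma~\ref{l.ren}. So the sum over $A_i$ is $e^{-\xi s_i}(V(s_i)+O(e^{-cN}))$. Moreover,
\[
e^{-\xi(s_1+s_2)}=e^{-\zeta n}e^{\xi(y(z_1)+y(z_2))}\Pi^\gamma .
\]
Bases with $\gap(B)\le n^{1/10}$ may be restored to the sum, by Lemma~\ref{l.fork}(1). Proposition~\ref{p.red} now gives
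\[
u(n)=\frac\mu a\sum_{B\in\cB_k}w^*(B)\gap(B)^+\,E\big[\Pi^\gamma V(s_1)V(s_2)\,\big|\,B\big]+o(1).
\]

\step{Step 4: Conclusion.}
Since $s_i\to\infty$, we may replace $V$ by $V_\infty$. The levels of dual vertices lie in $h(\frac12,\frac12)+\G$. Hence $V_\infty(s_1)V_\infty(s_2)=f_n(\beta^{-1}\log\Pi)$, where
\[
f_s(x)=V_\infty\big(s+h(\tfrac12,\tfrac12)-x\big)^2 .
\]
By Lemma~\ref{l.mart}, $u(n)-\Psi(n)\to0$ with $\Psi(s)=\frac\mu aM_\infty(f_s)$. This function is $\G$-periodic and Lipschitz. It is positive because $f_s\ge c$ and $M_\infty(1)>0$. \qed

\section{Percolation estimates}\label{s.perc}

\subsection{Proof of Proposition~\ref{p.gap}}
In both cases,
\begin{equation}\label{e.rate}
\sum_{\hgt G\ge r}w(G)=e^{-\xi r+o(r)}.
\end{equation}
For $d=2$, $\xi$ is the point-to-line decay rate of the subcritical dual percolation, by \cite[Section 8.1]{FH14}. For $d\ge3$, see \cite[Theorem 1.3]{FH26}. We first show that, for some $\epsilon>0$,
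\begin{equation}\label{e.mg}
\sum_{G\text{ neckless}}w(G)e^{(\xi+\epsilon)\hgt G}<\infty .
\end{equation}

Let $d=2$. A \emph{break point} of the cluster joining $0$ to $x$ is a vertex $z$, at a level between theirs, such that the cluster meets $\{|h-h(z)|\le a\}$ exactly in $\{z-e_1,z,z+e_1\}$. The separation of masses of Campanino and Ioffe \cite{CI}, for the dual vector $\xi\vec\ell$, states that $0$ and $x$ are connected without a break point with probability at most $Ce^{-\xi h(x)-c|x|}$. A break point gives a neck. Taking $0$ and $x$ to be extreme vertices of $G$, we obtain \eqref{e.mg}.

Let $d\ge3$. In \cite{FH24,FH26}, a \emph{renewal point} of an animal is a vertex $x$ that is its only vertex in $\{h(x)-a<h\le h(x)\}$. A \emph{string} is an animal whose two extreme vertices are renewal points, and its renewal points divide it into \emph{sausages}. Give a string the mass $e^{\zeta\hgt}$ times the probability that it is a cluster of the slab that it spans. This mass is multiplicative over sausages. On sausages it is a probability law, under which the height has an exponential moment \cite[Theorem 1.1]{FH26}.

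As in \cite{AK}, attach an $e_1$-edge to each end of $G$. This maps animals injectively to strings, and the string has mass at least $c\,w(G)e^{\zeta\hgt G}$. A single $e_1$-edge is a sausage of positive mass, and wherever it occurs it is a neck. So, if $G$ is neckless, it can occur only as the first or last sausage. For small $\epsilon$, the other sausages have total mass less than $1$ even after weighting by $e^{\epsilon\hgt}$. Summing a geometric series gives \eqref{e.mg}.

The diameter of a finite cluster has an exponential tail \cite[Chapters 5 and 8]{Gr}. With \eqref{e.mg}, H\"older's inequality gives the first claim of the proposition.

For the second, put $\varphi(z)=\sum_I\hat w(I)e^{zH(I)}$, summed over neckless bridges. The series $\sum_Gw(G)e^{z\hgt G}$ equals a sum over neckless animals, plus $\sum_j\varphi(z)^j$ times two sums over end pieces. By \eqref{e.mg}, all these sums over neckless animals, including $\varphi$, are finite for $z<\xi+\epsilon$. By \eqref{e.rate}, the whole series has abscissa of convergence $\xi$. Hence $\varphi(\xi)=1$. \qed

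\subsection{Case of $\Z^2$}
We prove Proposition~\ref{p.bk} for $d=2$, and Lemma~\ref{l.fork}.

\step{Step 1: Two dual clusters form a fork.}
Fix a vertex $x$ and $k_1,k_2$ of order $k$. Let $E$ be the event that some dual cluster $W$ contains two distinct clusters $A_1,A_2$ of the half-plane $\{h\le h(x)-2\}$ with the following properties: each comes within distance $1$ of the boundary line at a point within $k^3$ of $x$, and $A_i$ rises at least $k_i$ above $x$. The BK inequality and \eqref{e.clus} give
\[
P_p[E]\le k^Ce^{-\xi(k_1+k_2)}.
\]

Each piece of a connected subgraph of an animal lies in a piece of the animal. So containing a large piece is an increasing property, and the BK inequality applies again. Outside an event of probability $k^Ce^{-\xi(k_1+k_2)-cN}$, the following hold on $E$:
\begin{itemize}
\item each $A_i$ is $N/10$-regular and rises at most $k_i+N/2$ above $x$;
\item every connected open dual subgraph that is edge-disjoint from $A_1\cup A_2$ and meets a prescribed set of $k^{O(1)}$ vertices has diameter at most $N/10$.
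\end{itemize}
The rest of $W$ can attach to $A_i$ only at its lowest piece. So $W$ is an $N$-fork, whose walls are the parts of $A_1$ and $A_2$ above their lowest necks.

Conversely, let $W$ be a fork rooted at $x$. No path of $W$ in $\{h\le h(x)-2\}$ joins the tops of the walls, since such a path would confine the inner arc to that half-plane. So $E$ occurs. Applying the above with $N/2$ in place of $N$ proves Lemma~\ref{l.fork}(3).

\step{Step 2: Deep vertices.}
Suppose that $\BK(x)>r$. The dual circuit around $K_r(x)$ is open, except where it crosses edges that leave the half-plane. So it contains an open arc whose ends lie in $\{h\le h(x)-r+2\}$ and which crosses the ray $x+\R_+e_1$ an odd number of times. This arc lies within distance $r^2$ of $x$, except with probability $Ce^{-cr^2}$.

The initial and final segments of the arc lie in distinct dual clusters of $\{h\le h(x)-2\}$. Otherwise an open dual circuit would surround $x$, which lies in $K_\infty$. Thus $E$ occurs with $k_1=k_2=r-2$, and Proposition~\ref{p.bk} follows.

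Take $r=n-2l$ and $N=l^2$, and prescribe the $n^3$-neighbourhood of $\Lambda$ in Step 1. Outside a negligible event, $W$ is a fork and all other dual clusters there are small. The parity condition places $x$ between the walls. The root is thus no higher than $x$, and it is at most $N+1$ deeper. So $\cA$ holds, which is the first claim of Lemma~\ref{l.fork}.

\step{Step 3: Comparison with independent walls.}
Consider the forks in Lemma~\ref{l.fork}(1,2). By Step 1, their walls lie, above elevation $O(N)$, in distinct clusters $A_1,A_2$ of $\{y\ge2\}$. These contain vertices $x_1,x_2$ of elevation at most $3$ within distance $O(N^2)$ of the origin. Fix $x_1$ and $x_2$, at the cost of a factor $N^C$.

Let $\omega_1$ agree with the dual configuration on the half-plane edges that touch $A_1$, and let $\omega_2$ agree with it on the other half-plane edges. Complete both by fresh samples. Then $\omega_1$ and $\omega_2$ are independent percolations, and the cluster $G_i$ of $x_i$ in $\omega_i$ contains $A_i$. By \eqref{e.clus}, we may assume that $G_i$ is $N$-regular with height in $[k_i-3,k_i+N]$. The error is $k^Ce^{-\xi(k_1+k_2)-cN}$.

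Write $G_i$ as an end piece, followed by bridges $I_1,\dots,I_m$, followed by an end piece. Its weight is at most $Ce^{-\xi k_i}\prod_jP^*(I_j)$ times the values of $\hat we^{\xi\hgt}$ on the end pieces. The sums over end pieces are finite. Given an infinite sequence $(I_j)$, there are $O(N)$ possible values of $m$ and $N^C$ possible positions of $x_i$. Up to a factor $N^Ce^{-\xi(k_1+k_2)}$, we may therefore replace $G_1$ and $G_2$ by two independent $P^*$-chains started at the origin.

At each elevation, the walls are within $N^C$ of these chains. The walls do not cross, so the gap martingale of the chains satisfies $\Xi_m\ge-N^C$ until both reach elevation $\min(k_1,k_2)$. After $M=\lfloor k/(20N)\rfloor$ steps, the chains are still below elevation $k/4$. By \eqref{e.ruin}, the probability that $\Xi$ stays above $-N^C$ for these $M$ steps is at most $k^{-1/2+o(1)}$. This proves (1).

For (2), there must also be a step after $M$ at which $\Xi_m\le Ck^{1/10}$. Apply optional stopping from the first such step. The conditional mean of the final value of $\Xi+N^C$, on the event that it has stayed non-negative, is $O(k^{1/10})$. Since $|\gap(W)|$ exceeds this final value by at most $N^C$, we obtain the bound $k^{1/10-1/2+o(1)}$. \qed

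\subsection{Case $d\ge3$}\label{s.perc3}
We prove Proposition~\ref{p.bk} for $d\ge3$, and Lemma~\ref{l.typ}.

For large $J$, the slab $\{-J\le h\le-a\}$ percolates. Indeed, it contains a staircase of the blocks of \cite[Theorem 7.61]{Gr}, arranged as a copy of $\Z^2$, and \cite{LSS} applies. Let $E_0$ be the event that $[0,-e_1]$ is open and $-e_1$ is connected to infinity in this slab. Let $E_z$ be its translate by $z$. Then $P_p[E_0]>0$. Approximating $E_0$ by local events shows that
\[
\epsilon(M):=\sup_{|A|>M}P_p\Big[\bigcap_{z\in A}E_z^c\Big]\longrightarrow0\qquad\text{as }M\to\infty .
\]

Reveal $K_j(x)$ successively for $j\in J\N$. At stage $j$, no edge with an endpoint outside $\{h\ge h(x)-j\}$ has been examined. Call the stage \emph{narrow} if the rim has at most $M$ vertices, and \emph{wide} otherwise. We use two bounds.
\begin{itemize}
\item After a wide stage, $K_{j+J}(x)$ is finite with conditional probability at most $\epsilon(M)$. This is because the events $E_z$, for $z$ in the rim, depend on unexamined edges.
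\item After a narrow stage, all edges leaving the half-space from the rim are closed with conditional probability at least $(1-p)^{2dM}$. In that case $K_j(x)$ is the whole cluster of $x$.
\end{itemize}
By the second bound and \eqref{e.clus}, $K_j(x)$ is a narrow pit with a piece of diameter at least $N$ with probability at most $C(1+j)^Ce^{-\zeta j-cN}$.

Take $M$ so large that $\epsilon(M)\le e^{-2\zeta J}$. Suppose that $K_r(x)$ is a pit, and let $j$ be the last narrow stage up to $r-J$, with $j=0$ if there is none. The later stages cost a factor $Ce^{-2\zeta(r-j)}$. Summing over $j$ gives
\begin{equation}\label{e.pit}
P_p[K_r(x)\text{ is a pit}]\le C(1+r)^Ce^{-\zeta r}.
\end{equation}
The same sum gains a factor $e^{-c\sqrt n}$ if $r-j>\sqrt n$ or if $K_j(x)$ is not $\sqrt n$-regular. This proves Proposition~\ref{p.bk} and, by a union bound, Lemma~\ref{l.typ}(1,2).

For (3), consider the stages of the exploration of $K_{n/10}(y)$. The probability that this is a pit with at least half of its stages wide is at most $C(2\sqrt{\epsilon(M)})^{n/(10J)}$. For large $M$, this is below $e^{-2\zeta n}$.

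For the remaining case, condition on $K_{n-2\sqrt n}(x)$ and delete its vertices. The remaining edges are unconditioned. On the event that the two pits are disjoint, the exploration from $y$ is unchanged by the deletion. It dies at each narrow stage with conditional probability at least $(1-p)^{2dM}$, whatever set has been deleted. So it survives $n/(20J)-2$ narrow stages with probability at most $e^{-cn}$. With \eqref{e.pit}, two disjoint pits have probability at most $n^Ce^{-\zeta(n-2\sqrt n)-cn}+e^{-2\zeta n}$. A union bound over $x$ and $y$ completes the proof. \qed

\end{document}
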